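\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{ex}[subsection]{Example}

\begin{document}

\title{Iterated Kodaira fibrations and their fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By a theorem of Siu \cite{siu2} and Beauville \cite[appendix]{cat1},
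sharpened by Catanese \cite{cat2}, the fundamental group of a compact
K\"ahler manifold $X$ detects its fibrations over curves. A surjection
from $\pi_1(X)$ onto a surface group of genus at least two is induced
by a holomorphic map, as soon as its kernel is finitely generated.
Kapovich \cite{kapovich}, Hillman \cite{hillman} and Kotschick
\cite{kotschick} obtained from this a topological characterization of
Kodaira fibrations: a compact complex surface with the homotopy type
of a surface bundle over a surface, both of genus at least two, is a
smooth holomorphic family of curves over a curve. Jost and Yau
\cite{jy} had earlier treated the deformations of Kodaira's surfaces;
see \cite{cat3} for a survey. Kodaira's construction can be iterated
to give towers of smooth families of curves in any dimension (see
\cite{lp}). So one would like to know whether these towers can also be
recognized by their topology. The higher dimensional results that I know of concern products.
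Products of curves can be recognized, even from profinite data
\cite{hlpsv}, and Bregman and Zhang \cite{bz} and Nicol\'as
\cite{nicolas} have given conditions which force a K\"ahler group with
a normal surface subgroup to be virtually a product.

I will show that the answer is yes in every dimension. A compact
K\"ahler manifold which is homotopy equivalent to an iterated surface
bundle, with fibres of genus at least two, is biholomorphic to an
iterated Kodaira fibration (corollary~\ref{cor:homotopy}). This is a
special case of two stronger theorems. The first extends the theorem
of Siu, Beauville and Catanese to towers. Any surjection, with
finitely generated kernel, from $\pi_1(X)$ onto the fundamental group
of such a bundle is induced by a holomorphic map to an iterated
Kodaira fibration (theorem~\ref{thm:main}). In particular, the total
space of the bundle has a K\"ahler structure if and only if its
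fundamental group is a K\"ahler group. The second says that iterated
Kodaira fibrations are already characterized among compact K\"ahler
manifolds by their profinite homotopy types
(theorem~\ref{thm:profinite}).

The obvious way to build the tower would be to apply the Siu-Beauville
theorem to the fibres of the map constructed at the previous step.
This cannot prove theorem~\ref{thm:main}. For example, $X$ could be a
complete intersection surface in a tower of dimension ten, so that
most of these maps are finite and not surjective. I use harmonic maps
to Teichm\"uller space instead, an approach which goes back to Jost
and Yau. The main analytic input is the theorem of Daskalopoulos and
Mese \cite{dm}, which makes such maps holomorphic or antiholomorphic
when their rank is at least three. The work is to dispense with the
rank condition. Theorem~\ref{thm:normal} does so for the action of a
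group on a normal surface subgroup, and produces a family of pointed
curves over $X$. Theorem~\ref{thm:extend} then carries the family
from $X$ to the part of the tower already built, however small the
image of $X$ may be.

\section{Review of Teichm\"uller spaces}

The material of this section is standard; see \cite{fm,wolpert}.
Manifolds are connected, $\tilde X$ denotes the universal cover of
$X$, and base points are suppressed. A {\em surface group} is the
fundamental group of a closed orientable surface of genus at least
two. Fix such a surface $\Sigma$, and let $\pi=\pi_1(\Sigma)$.

Let $T$ and $T^1$ be the Teichm\"uller spaces of marked hyperbolic
structures on $\Sigma$ and on $\Sigma$ minus a point. The
corresponding extended mapping class groups are $\Out(\pi)$ and
$\Aut(\pi)$. We write $(\T,\M)$ for either of the pairs
$(T,\Out(\pi))$ and $(T^1,\Aut(\pi))$. An orientation of $\Sigma$
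determines a complex structure on $\T$, and the opposite orientation
gives the conjugate structure. The orientation preserving subgroup
$\M^+\subset \M$ acts holomorphically, and the other elements act
antiholomorphically. We need the following facts.

\begin{enumerate}
\item[(T1)] $\T$ is contractible. The group $\M$ is virtually torsion
  free and acts properly discontinuously. The Weil-Petersson metric is
  an $\M$-invariant real analytic K\"ahler metric of negative
  sectional curvature. Although it is incomplete, any two points are
  joined by a unique geodesic.
\item[(T2)] The hyperbolic length of an essential nonperipheral simple
  closed curve is a strictly plurisubharmonic function on $\T$.
\item[(T3)] A subgroup of $\M^+$ is {\em sufficiently large} if it
  contains two pseudo-Anosov elements with disjoint sets of fixed
  points on Thurston's boundary. This holds if and only if the
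  subgroup is not virtually cyclic and preserves no nonempty
  multicurve \cite{mp}. (Finite groups count as virtually cyclic.)
\item[(T4)] Filling in the puncture gives an equivariant holomorphic
  submersion $b:T^1\to T$. The fibre over $t$ is the universal cover
  of the marked curve corresponding to $t$, and $\pi=\Inn(\pi)$ acts
  on it by deck transformations. The quotient $T^1/\pi\to T$ is the
  universal curve \cite{bers}.
\end{enumerate}

Let $X$ be a compact K\"ahler manifold. A homomorphism
$\rho:\pi_1(X)\to \M$ will be called {\em large} if its image contains
a sufficiently large subgroup of $\M^+$. This is unaffected by passing
to a finite cover of $X$. We say that a map $v:\tilde X\to \T$
{\em realizes} $\rho$ if it is holomorphic, nonconstant and
$\rho$-equivariant. In this case $\rho$ takes values in $\M^+$,
because $\rho(\gamma)\circ v=v\circ\gamma$ is holomorphic and
nonconstant. The next lemma is well known over curves \cite{shiga}.

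\begin{lemma}\label{lemma:large}
If $\rho$ is realized by a map $v$, then $\rho$ is large.
\end{lemma}

\begin{proof}
After passing to a finite cover, we may assume that the image
$G\subset\M^+$ is torsion free. Then $v$ descends to a nonconstant
holomorphic map $\bar v:X\to \T/G$ of K\"ahler manifolds.

If $G$ preserves a nonempty multicurve, its total length is a strictly
plurisubharmonic function on $\T/G$. The pullback to $X$ is constant
by the maximum principle, and this forces $d\bar v=0$.

If $G$ is virtually cyclic, then $H^2(\T/G,\R)=H^2(G,\R)=0$. So the
Weil-Petersson form $\omega$ is exact, and
$\int_X \bar v^*\omega\wedge\kappa^{\dim X-1}=0$ for a K\"ahler form
$\kappa$. Again $d\bar v=0$. The lemma now follows from (T3).
\end{proof}

\begin{ex}\label{ex:curve}
Let $C$ be a compact Riemann surface with an isomorphism
$\pi_1(C)\cong\pi$. This determines an orientation of $\Sigma$ and a
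point $t\in T$. The inclusion $\tilde C=b^{-1}(t)\subset T^1$ realizes
$\pi\to \Aut(\pi)$. In particular, $\Inn(\pi)$ is sufficiently large.
\end{ex}

\section{Equivariant harmonic maps}

The {\em rank} of a smooth map will mean the maximum of the real ranks
of its differentials. A map $u$ from a complex manifold to a
Riemannian manifold is {\em pluriharmonic} if, in local holomorphic
coordinates $z_i$,
\begin{equation}\label{eq:ph}
\nabla_{\bar\jmath}\, u_i=0,\qquad\text{where } u_i=du(\partial/\partial z_i).
\end{equation}
Such a map is harmonic for every K\"ahler metric, and it remains
pluriharmonic after precomposition with a holomorphic map. Holomorphic
maps to K\"ahler manifolds are pluriharmonic.

\begin{thm}[Daskalopoulos-Mese {\cite{dm}}]\label{thm:dm}
Let $X$ be a compact K\"ahler manifold, and let
$\rho:\pi_1(X)\to\M^+$ be large. Then there is a $\rho$-equivariant
pluriharmonic map $u:\tilde X\to \T$, for the Weil-Petersson metric.
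If $u$ has rank at least three, it is holomorphic or antiholomorphic.
\end{thm}

To be precise, an equivariant harmonic map to the metric completion of
$\T$ exists by \cite{dw}. By \cite[thm 1.1]{dm}, it is a pluriharmonic
map into a single stratum and satisfies the last assertion. The
strata other than $\T$ correspond to nonempty multicurves, so they are
excluded by (T3).

\begin{lemma}\label{lemma:unique}
Let $\rho:\pi_1(X)\to \M$ be large. Then there is exactly one
$\rho$-equivariant harmonic map $u_\rho:\tilde X\to\T$. It is
pluriharmonic, real analytic and of rank at least two. It does not
change when $X$ is replaced by a finite cover.
\end{lemma}

\begin{proof}
Let $u$ be an equivariant harmonic map. If its rank were at most one,
its image would be a point or lie on a geodesic
\cite[thm 3]{sampson}. The image of $\rho$ would then act
isometrically and properly discontinuously on a point or an interval,
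so it would be virtually cyclic. Therefore $u$ has rank at least two.

Uniqueness follows by Hartman's argument \cite{hartman}. If $u'$ is
another such map, then $d(u,u')^2$ descends to a subharmonic function
on $X$, which must be constant. Suppose that the constant is not zero.
Since the curvature is negative, the second variation formula shows
that $du$ takes values in the line tangent to the geodesic from $u$ to
$u'$. This contradicts the previous paragraph.

For existence, let $u$ be given by theorem~\ref{thm:dm} for the cover
of $X$ corresponding to $\rho^{-1}(\M^+)$. This subgroup is normal, so
$\rho(\gamma)^{-1}\circ u\circ\gamma$ is harmonic and equivariant
under it for every $\gamma\in\pi_1(X)$. By uniqueness, $u$ is
equivariant under all of $\pi_1(X)$. It is real analytic because it is
harmonic for the flat metric in each coordinate chart, and the target
metric is real analytic. The last statement follows from uniqueness.
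\end{proof}

Maps of rank two factor through curves. Statements of this kind are
due to Jost and Yau \cite{jy} and Carlson and Toledo \cite{ct}. I
include a proof for the present target, in which the fibration is
obtained by an argument of Totaro \cite{totaro}. By a {\em pencil} on
$X$, I mean a holomorphic map with connected fibres onto a compact
Riemann surface.

\begin{prop}\label{prop:rank2}
Suppose that $\rho:\pi_1(X)\to\M^+$ is large with torsion free image
$G$, and that $u_\rho$ has rank two. Then the induced map
$\bar u:X\to \T/G$ is constant on the fibres of a pencil.
\end{prop}

\begin{proof}
Write $u=u_\rho$. Consider a point where the image of $du$ is a plane
$P$. From \eqref{eq:ph}, the curvature tensor of $\T$ satisfies
$$R(u_{\bar\jmath},u_{\bar k})u_i=[\nabla_{\bar\jmath},\nabla_{\bar k}]u_i=0.$$
If the $u_i$ spanned $P\otimes\C$, then so would their conjugates, and
$P$ would have sectional curvature zero. Therefore the $u_i$ span a
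complex line $L$, and $P\otimes \C=L\oplus\bar L$. It follows that
$\ker du$ is a complex hyperplane at this point.

By Sard's theorem \cite[3.4.3]{federer}, the image of the set where
$d\bar u$ has rank at most one has zero two dimensional Hausdorff
measure, whereas $\bar u(X)$ does not. So some nonempty fibre of
$\bar u$ consists of points of rank two. Let $F$ be one of its
connected components. By the constant rank theorem, the image of the
germ $(X,x)$, for $x\in F$, is the germ of a two dimensional
submanifold. This germ is locally constant in $x$, hence constant.
Thus a neighbourhood of $F$ is mapped submersively to a disc. As $F$
is compact, it has a neighbourhood $U$ diffeomorphic to $F\times D$,
for a disc $D$, on which $\bar u$ is the projection. The fibres $F_t$,
$t\in D$, with $F_0=F$, are disjoint compact connected complex
hypersurfaces, and they are isotopic to each other.

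Let $A$ be the cokernel of $\Alb(F)\to \Alb(X)$. Suppose that
$A\ne0$. The map $X\to A$ is nonconstant. Its restriction to $F_t$ is
zero on $H_1$, and so is constant. Therefore the map has complex rank
at most one on $U$, hence everywhere, and its image is a curve.

Suppose that $A=0$. Then $\Pic^0(X)\to\Pic^0(F)$ has finite kernel.
For distinct nonzero $s,t\in D$, the line bundle $\OO(F_s-F_t)$ lies
in this kernel, so it has finite order. This gives a holomorphic map
$X\to\PP^1$ whose fibres over $0$ and $\infty$ are multiples of $F_s$
and $F_t$. It is constant on the other $F_r$, since it has no poles
there.

In either case, Stein factorization yields a pencil $p:X\to C$ which
is constant on each $F_t$. The restriction of $d\bar u$ to $\ker dp$
is real analytic on the connected open set where $dp\ne 0$, and it
vanishes on the intersection with $U$. So it vanishes identically, and
$\bar u$ is constant on the smooth fibres of $p$. Since $p$ is open,
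any two points in one fibre are limits of pairs of points lying in
common smooth fibres. Hence $\bar u$ is constant on all fibres.
\end{proof}

The next theorem says that a nonisotrivial smooth family of curves
extends from a compact submanifold whenever its monodromy does. It is
analogous to a result of Simpson on variations of Hodge structure
\cite[\S 4]{simpson}.

\begin{thm}\label{thm:extend}
Let $h:Z\to X$ be a holomorphic map of compact K\"ahler manifolds, and
let $\rho:\pi_1(X)\to\M$ be a homomorphism. If $\rho\circ h_*$ is
realized by $v$, then $\rho$ is realized by a unique map $u$, and
$v=u\circ\tilde h$.
\end{thm}

\begin{proof}
By lemma~\ref{lemma:large}, $\rho\circ h_*$ is large, and therefore so
is $\rho$. Let $u=u_\rho$. Both $v$ and $u\circ \tilde h$ are
pluriharmonic and equivariant, so they coincide by
lemma~\ref{lemma:unique}. It remains to see that $u$ is holomorphic.
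For this, we can pass to finite covers of $X$ and $Z$, and assume that
the image $G$ of $\rho$ is a torsion free subgroup of $\M^+$.

If $u$ has rank at least three, it is holomorphic or antiholomorphic.
The second possibility would make $v$ constant.

If $u$ has rank two, then proposition~\ref{prop:rank2} gives
$\bar u=a\circ p$, for a pencil $p:X\to C$ and a map $a:C\to \T/G$.
The composite $a\circ p\circ h$ is holomorphic and nonconstant,
because it is induced by $v$. So $p\circ h$ is nonconstant, and it has
a holomorphic section over some open disc in $C$. It follows that $a$
is holomorphic on this disc. Thus $\bar\partial u$ vanishes on an open
set, and hence everywhere by analyticity.
\end{proof}

\section{Normal surface subgroups}

Recall that a pencil $p:X\to C$ with smooth fibre $F$ gives an exact
sequence
\begin{equation}\label{eq:orb}
\pi_1(F)\to\pi_1(X)\to \pi_1^{orb}(C)\to 1,
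\end{equation}
where the orbifold structure records the multiplicities of the fibres
\cite{cat2}. The group $\pi_1^{orb}(C)$ is either virtually abelian or
a cocompact Fuchsian group. In the second case, every nontrivial
finitely generated normal subgroup has finite index \cite{greenberg}.

\begin{thm}\label{thm:normal}
Let $X$ be a compact K\"ahler manifold, and let
$\phi:\pi_1(X)\to\Gamma$ be a surjection with finitely generated
kernel. Suppose that $\Gamma$ contains the surface group $\pi$ as a
normal subgroup. Then, for one of the orientations of $\Sigma$, the
action by conjugation $\rho:\pi_1(X)\to\Aut(\pi)$ is realized by a map
$\tilde X\to T^1$.
\end{thm}

\begin{proof}
The image of $\rho$ contains $\Inn(\pi)$, so $\rho$ is large by
example~\ref{ex:curve}. We have to show that $u=u_\rho$ is holomorphic
for one of the orientations. By theorem~\ref{thm:dm}, we may assume
that it has rank two.

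We claim that $\Inn(\pi)$ has finite index in the image of $\rho$.
Choose a finite cover $X'\to X$ such that $\rho(\pi_1(X'))$ is a
torsion free subgroup of $\M^+$. By proposition~\ref{prop:rank2} and
\eqref{eq:orb}, the restriction of $\rho$ to $\pi_1(X')$ factors
through the orbifold group $\Lambda$ of a pencil on $X'$. The subgroup
$N=\phi^{-1}(\pi)\cap\pi_1(X')$ is finitely generated and normal in
$\pi_1(X')$, and $\rho(N)$ has finite index in $\Inn(\pi)$. Hence
$\Lambda$ is Fuchsian, and the image of $N$ in it is nontrivial,
finitely generated and normal. So this image has finite index, which
proves the claim.

Let $X_0\to X$ be the finite cover corresponding to
$\rho^{-1}(\Inn(\pi))$. Then
$$\phi(\pi_1(X_0))=\pi\times Z_\Gamma(\pi),$$
where $Z_\Gamma(\pi)$ is the centralizer. In particular, the
centralizer is finitely generated. Therefore the surjection
$\rho:\pi_1(X_0)\to \Inn(\pi)=\pi$ has the finitely generated kernel
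$\phi^{-1}(Z_\Gamma(\pi))$. Apply proposition~\ref{prop:rank2} again,
now to $X_0$. We get a pencil $p:X_0\to C$ and a surjection
$\pi_1^{orb}(C)\to\pi$. Its kernel is finitely generated and of
infinite index, so it is trivial. As $\pi$ is torsion free, there are
no orbifold points and $\pi_1(C)\cong\pi$.

Orient $\Sigma$ as in example~\ref{ex:curve}. The composite
$$\tilde X\xrightarrow{\ \tilde p\ }\tilde C\subset T^1$$
is holomorphic and $\pi_1(X_0)$-equivariant. It equals $u$ by
lemma~\ref{lemma:unique}.
\end{proof}

In more geometric terms, $\rho$ is the monodromy of a smooth
holomorphic family of curves over $X$ with a holomorphic section.

\section{Iterated Kodaira fibrations}

An {\em iterated surface bundle} is a tower of closed manifolds
$$Y=Y_n\to Y_{n-1}\to\dots\to Y_0=pt$$
in which each map is a smooth bundle whose fibre is a closed
orientable surface of genus at least two. It is an {\em iterated
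Kodaira fibration} if the $Y_i$ are complex manifolds and the maps are
holomorphic. In this case the $Y_i$ are projective, because the
relative canonical bundles are relatively ample. I allow isotrivial
steps. By lemma~\ref{lemma:large} and (T1), these are exactly the
steps with finite monodromy, so the results apply equally well if one
prefers to exclude them.

A {\em polysurface group} is a group $\Gamma$ together with a chain
$$\Gamma=\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_n=1$$
of normal subgroups of $\Gamma$, such that each $\Gamma_i/\Gamma_{i+1}$
is a surface group. An iterated surface bundle is aspherical, and its
fundamental group is a polysurface group with
$\Gamma/\Gamma_i=\pi_1(Y_i)$.

Since $\pi$ has trivial centre, any extension
$1\to\pi\to Q'\to Q\to1$ is determined by its outer action:
\begin{equation}\label{eq:fibreprod}
Q'=Q\times_{\Out(\pi)}\Aut(\pi).
\end{equation}
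The following lemma is the geometric counterpart.

\begin{lemma}\label{lemma:step}
Let $f:X\to Y$ be a holomorphic map of compact K\"ahler manifolds which
is surjective on fundamental groups. Suppose that
$\rho:\pi_1(X)\to\Aut(\pi)$ is realized by a map $w$, and that the
induced homomorphism to $\Out(\pi)$ factors through $\pi_1(Y)$. Then
there is a smooth holomorphic family of curves $Y'\to Y$ with
$$\pi_1(Y')=\pi_1(Y)\times_{\Out(\pi)}\Aut(\pi),$$
and a holomorphic lift $f':X\to Y'$ of $f$ with $f'_*=(f_*,\rho)$.
\end{lemma}

\begin{proof}
There is a $\pi_1(Y)$-equivariant holomorphic map $u:\tilde Y\to T$
such that $u\circ\tilde f=b\circ w$. If $b\circ w$ is nonconstant,
this is theorem~\ref{thm:extend}. Otherwise we take $u$ to be the
same constant, which is equivariant because $f_*$ is surjective.

Let $Q'$ be the displayed fibre product. It preserves the orientation
of $\Sigma$, since $\rho$ does and $f_*$ is surjective. So it acts
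holomorphically on the complex manifold $\tilde Y\times_T T^1$. This
manifold is a disc bundle over $\tilde Y$, hence simply connected. By
(T4), its quotient by $\pi$ is the pullback of the universal curve to
$\tilde Y$. The group $Q'/\pi=\pi_1(Y)$ acts on the quotient covering
the action on $\tilde Y$, and therefore freely and properly
discontinuously. Set $Y'=(\tilde Y\times_TT^1)/Q'$, and let $f'$ be
induced by $(\tilde f,w)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a compact K\"ahler manifold, let $\Gamma$ be a polysurface
group, and let $\phi:\pi_1(X)\to\Gamma$ be a surjection with finitely
generated kernel. Then there is an iterated Kodaira fibration $Y$,
with compatible isomorphisms $\pi_1(Y_i)\cong\Gamma/\Gamma_i$, and a
holomorphic map $f:X\to Y$ inducing $\phi$.
\end{thm}

\begin{proof}
Suppose that we have constructed the tower up to $Y_i$, together with
a holomorphic map $f_i:X\to Y_i$ inducing
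$\pi_1(X)\to\Gamma/\Gamma_i$. This is trivial for $i=0$.

The kernel of $\pi_1(X)\to\Gamma/\Gamma_{i+1}$ is an extension of
$\Gamma_{i+1}$ by $\ker\phi$, so it is finitely generated. Apply
theorem~\ref{thm:normal} to this surjection and the normal subgroup
$\pi=\Gamma_i/\Gamma_{i+1}$. It shows that the action
$\rho:\pi_1(X)\to\Aut(\pi)$ is realized. The outer action factors
through $\Gamma/\Gamma_i=\pi_1(Y_i)$. So lemma~\ref{lemma:step} gives
$Y_{i+1}\to Y_i$ and $f_{i+1}$. By \eqref{eq:fibreprod},
$\pi_1(Y_{i+1})=\Gamma/\Gamma_{i+1}$ and $f_{i+1}$ induces the
required homomorphism.
\end{proof}

The condition on the kernel cannot be dropped, since every finitely
generated group is a quotient of a surface group.

\begin{cor}\label{cor:homotopy}
A compact K\"ahler manifold which is homotopy equivalent to an iterated
surface bundle is biholomorphic to an iterated Kodaira fibration with
the same chain of subgroups.
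\end{cor}

\begin{proof}
We finish as in \cite{siu1}. Call the manifold $X$, and apply the
theorem with $\phi$ an isomorphism. Since $X$ and $Y$ are aspherical,
$f$ is a homotopy equivalence. So they have the same dimension, and
$f$ has degree one. The K\"ahler class of $X$ lies in $f^*H^2(Y,\R)$,
so it restricts to zero on every fibre of $f$. Therefore the fibres
are finite. A finite holomorphic map of degree one between compact
complex manifolds is biholomorphic.
\end{proof}

\begin{cor}\label{cor:diffeo}
The fundamental group of an iterated surface bundle $E$ is a K\"ahler
group if and only if $E$ is diffeomorphic, as a tower, to an iterated
Kodaira fibration. Every K\"ahler polysurface group is the fundamental
group of an aspherical smooth projective variety.
\end{cor}

\begin{proof}
The last statement is immediate from the theorem. Suppose that
$\pi_1(E)$ is K\"ahler, and let $Y$ be the resulting tower. By Earle
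and Eells \cite{ee}, smooth $\Sigma$-bundles over a given manifold are
classified by their monodromy in $\Out(\pi)$. So a diffeomorphism
$E_i\cong Y_i$ inducing the given isomorphism of fundamental groups
lifts to a bundle isomorphism $E_{i+1}\cong Y_{i+1}$ inducing the
given isomorphism on the group of the fibre. By \eqref{eq:fibreprod},
it induces the given isomorphism $\pi_1(E_{i+1})\cong\pi_1(Y_{i+1})$,
and we can continue. The converse is clear.
\end{proof}

For instance, a nonisotrivial smooth family of curves over a compact
curve has positive signature (see \cite{cat3}). So the fundamental
group of an oriented surface bundle over a surface, with both genera
at least two, infinite monodromy and signature zero, is never
K\"ahler. We can also say how much of the complex structure is left
undetermined by the topology.

\begin{prop}
Let $Y$ and $Y'$ be iterated Kodaira fibrations, and let
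$\alpha:\pi_1(Y)\to\pi_1(Y')$ be an isomorphism matching the two
chains. Suppose that at each step with finite monodromy, the resulting
isomorphism of surface groups is induced by a biholomorphism of the
fibres. Then $\alpha$ is induced by a biholomorphism $Y\cong Y'$.
\end{prop}

\begin{proof}
Suppose that $Y_i$ and $Y_i'$ have been identified. The family
$Y_{i+1}\to Y_i$ is recovered from the orientation of $\Sigma$ and the
classifying map $\tilde Y_i\to T$, as in the proof of
lemma~\ref{lemma:step}, and likewise for $Y'_{i+1}$. If the monodromy
is finite, the classifying maps are constant, and these data agree by
assumption. Otherwise the maps are nonconstant, and they agree by
lemmas~\ref{lemma:large} and \ref{lemma:unique}. The orientations
then agree as well, because a nonconstant map cannot be both
holomorphic and antiholomorphic.
\end{proof}

\section{Profinite completions}

Write $\hat G$ for the profinite completion of $G$. A closed manifold
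$X$ is an {\em algebraic $K(\pi,1)$} if the natural map
$$H^*(\hat\pi_1(X),M)\to H^*(X,M)$$
is an isomorphism for every finite $\hat\pi_1(X)$-module $M$. The same
then holds for direct limits of finite modules, and the property
passes to finite covers. A {\em profinite polysurface group} is a
profinite group with a chain of closed normal subgroups
$\Pi=\Pi_0\supset\dots\supset\Pi_n=1$ whose successive quotients are
completions of surface groups. We recall some facts about a surface
group $\pi$.

\begin{enumerate}
\item[(P1)] The group $\hat\pi$ has trivial centre. A topologically
  finitely generated closed normal subgroup of it is trivial or open
  \cite[\S 1]{mt}.
\item[(P2)] The maps $\pi\to\hat\pi$ and $\Out(\pi)\to\Out(\hat\pi)$
  are injective \cite{grossman}.
\item[(P3)] An exact sequence $1\to\pi\to Q'\to Q\to 1$ remains exact
  after completion \cite{anderson}. Iterated surface bundles are
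  algebraic $K(\pi,1)$'s \cite[I \S 2.6]{serre}.
\end{enumerate}

The difficulty in the profinite setting is that no discrete surface
group is given, so there is no Teichm\"uller space to map to. We will
find the discrete group on a fibre, and for this we need to know that
the fibres have the expected cohomology. Arguments in a similar spirit
were used by Liu, Maxim and Wang \cite{lmw} for maps to other
aspherical varieties. Fix a prime $\ell$.

\begin{lemma}\label{lemma:conservative}
Let $Y$ be an iterated Kodaira fibration, and let $\N$ be a bounded
constructible complex of sheaves of $\F_\ell$-vector spaces on $Y$. If
$H^*(Y,\N)=0$, then $\N=0$.
\end{lemma}

\begin{proof}
First suppose that $Y$ is a curve of genus $g\ge2$. A perverse sheaf
$P$ on $Y$ has cohomology only in degrees $-1,0,1$. If it has generic
rank $r$, and its spaces of vanishing cycles have dimensions $m_y$,
then \cite{dimca}
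$$\chi(Y,P)=(2g-2)r+\sum_y m_y.$$
This is positive when $P\ne0$, so in that case $H^0(Y,P)\ne0$. In the
spectral sequence
$$E_2^{ab}=H^a(Y,{}^p\mathcal H^b\N)\Rightarrow H^{a+b}(Y,\N)$$
no differential enters or leaves the column $a=0$. Hence all the
perverse cohomology sheaves of $\N$ vanish.

In general, let $q:Y_n\to Y_{n-1}$ be the last map. By induction,
$Rq_*\N=0$. By proper base change, the restriction of $\N$ to each
fibre of $q$ has no cohomology. So it is zero by the case of curves.
\end{proof}

\begin{prop}\label{prop:fibres}
Let $f:X\to Y$ be a holomorphic map from a compact complex manifold,
which is an algebraic $K(\pi,1)$, to an iterated Kodaira fibration.
Suppose that $\hat\pi_1(X)\to\hat\pi_1(Y)$ is surjective with kernel
$K$, and that $\bigoplus_j H^j(K,\F_\ell)$ is finite. Then
$$H^j(f^{-1}(y),\F_\ell)\cong H^j(K,\F_\ell)$$
for all $j$ and all $y\in Y$.
\end{prop}

\begin{proof}
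Let $I^\bullet$ be an injective resolution of $\F_\ell$ in the
category of discrete $\F_\ell[\hat\pi_1(X)]$-modules. Then
$J^\bullet=(I^\bullet)^K$ is a complex of injective discrete
$\F_\ell[\hat\pi_1(Y)]$-modules, with cohomology $H^*(K,\F_\ell)$. We
regard these as complexes of local systems on $X$ and $Y$. The
inclusion $f^*J^\bullet\subset I^\bullet$ gives a morphism
$$c:J^\bullet\to Rf_*I^\bullet\cong Rf_*\F_\ell.$$
The composite
$$H^*(\hat\pi_1(X),\F_\ell)=H^*(\hat\pi_1(Y),J^\bullet)\to
H^*(Y,J^\bullet)\xrightarrow{\ c\ } H^*(X,\F_\ell)$$
is the comparison map for $X$, so it is an isomorphism. The first
arrow is an isomorphism by (P3). Therefore the cone of $c$ has no
cohomology on $Y$. It is bounded and constructible, because $f$ is
proper and holomorphic and $H^*(K,\F_\ell)$ is finite. By
lemma~\ref{lemma:conservative}, $c$ is an isomorphism. Now take
stalks.
\end{proof}

The next lemma is a variant of the profinite Siu-Beauville theorem of
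\cite{hlpsv}. If $U\subset\hat\pi$ is an open subgroup, then it is the
completion of a surface group, whose genus we denote by $g_U$.

\begin{lemma}\label{lemma:sb}
Let $F$ be a compact K\"ahler manifold, and let
$\psi:\hat\pi_1(F)\to\hat\pi$ be a continuous surjection. For an open
subgroup $U\subset\hat\pi$, let $F_U\to F$ be the corresponding cover.
Suppose that $b_1(F_U)\le 2g_U+c$ for a constant $c$ independent of
$U$. Then there is a pencil $F\to C$, and an isomorphism
$\hat\pi_1(C)\cong\hat\pi$ under which the pencil induces $\psi$.
\end{lemma}

\begin{proof}
Choose an embedding $\Q_\ell\subset\C$. The subspace
$\psi^*H^1(\hat\pi,\Q_\ell)\otimes\C$ of $H^1(F,\C)$ contains a plane
on which the cup product vanishes. By the isotropic subspace theorem
\cite{cat1}, this plane is pulled back along a pencil $F\to C$. Let
$A\subset\hat\pi$ be the closure of the image of the fundamental group
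of a smooth fibre. It is topologically finitely generated, and it is
normal by \eqref{eq:orb}. It is not open, since otherwise
$H^1(\hat\pi,\Q_\ell)$ would inject into the cohomology of the fibre.
So $A=1$ by (P1), and $\pi_1(F)\to\hat\pi$ factors through
$\pi_1^{orb}(C)$.

An open subgroup $U$ now determines a connected branched cover
$C_U\to C$ of degree $[\hat\pi:U]$, and $F_U$ maps onto $C_U$. The
orbifold group of $C_U$ has dense image in $U$. Thus
$$2g_U\le 2g(C_U)\le b_1(F_U)\le 2g_U+c.$$
If $U'\subset U$ is open of index $e$, the Riemann-Hurwitz formula
gives
$$e\,(g(C_U)-1)\le g(C_{U'})-1\le e\,(g_U-1)+c/2.$$
Letting $e\to\infty$, we find that $g(C_U)=g_U$ for all $U$. By
Riemann-Hurwitz again, every $C_U\to C$ is unramified. Therefore
$\psi$ factors through a surjection $\hat\pi_1(C)\to\hat\pi$. The two
groups are isomorphic, as the genera agree, and a surjective
endomorphism of a topologically finitely generated profinite group is
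bijective.
\end{proof}

\begin{thm}\label{thm:profinite}
A compact K\"ahler manifold $X$ is an iterated Kodaira fibration if
and only if it is an algebraic $K(\pi,1)$ and $\Pi=\hat\pi_1(X)$ is a
profinite polysurface group. In this case, every chain
$(\Pi_i)$ making $\Pi$ into a profinite polysurface group comes from
a holomorphic tower $X=Y_n\to\dots\to Y_0$.
\end{thm}

\begin{proof}
One direction is (P3). Conversely, suppose that we have an iterated
Kodaira fibration $Y=Y_i$ and a holomorphic map $f:X\to Y$ which
identifies $\hat\pi_1(Y)$ with $\Pi/\Pi_i$. We start with $i=0$.
Every open subgroup of $\Pi_i$ is an iterated extension of completed
surface groups, so its total $\F_\ell$-cohomology is finite. In
particular, proposition~\ref{prop:fibres} shows that the fibres of $f$
are nonempty and connected.

If $i=n$, the fibres are compact analytic sets with the cohomology of
a point. So they are points, and $f$ is biholomorphic.

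Suppose that $i<n$, and let $F$ be a general fibre of $f$. Given an
open subgroup $K\subset\Pi_i$, choose an open subgroup $W\subset\Pi$
with $W\cap\Pi_i=K$. Let $X_W\to Y_W$ be the induced map between the
covers associated to $W$ and to its image in $\Pi/\Pi_i$. By Stein
factorization, $Y_W$ is again an iterated Kodaira fibration. One of
the fibres of this map is the cover $F_K\to F$ associated to the
$\pi_1(F)$-set $\Pi_i/K$. So proposition~\ref{prop:fibres} gives
\begin{equation}\label{eq:FK}
H^j(F_K,\F_\ell)\cong H^j(K,\F_\ell).
\end{equation}
The case $j=0$ shows that $\hat\pi_1(F)\to\Pi_i$ is surjective. When
$K$ is the preimage of an open subgroup $U\subset\Pi_i/\Pi_{i+1}$, the
case $j=1$ gives
$$b_1(F_K)\le\dim H^1(K,\F_\ell)\le 2g_U+\dim H^1(\Pi_{i+1},\F_\ell).$$
Therefore lemma~\ref{lemma:sb} provides a pencil $F\to C$ which
identifies $\Pi_i/\Pi_{i+1}$ with $\hat\pi$, where $\pi=\pi_1(C)$.

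By (P2), the discrete group $\pi$ is the image of $\pi_1(F)$ in
$\Pi/\Pi_{i+1}$. The image of $\pi_1(F)$ in $\pi_1(X)$ is normal,
because $f$ is a fibre bundle over a Zariski open set $Y^\circ$ and
$\pi_1(f^{-1}Y^\circ)\to\pi_1(X)$ is surjective. So conjugation
defines a homomorphism
$$\rho:\pi_1(X)\to\Aut(\pi).$$
Its pullback to $\pi_1(F)$ is realized by
$\tilde F\to\tilde C\subset T^1$, as in example~\ref{ex:curve}. By
theorem~\ref{thm:extend}, applied to the inclusion $F\subset X$,
$\rho$ itself is realized.

The map $\pi_1(X)\to\pi_1(Y)$ is surjective, since $f$ has connected
fibres. Its kernel maps into $\Pi_i$, so it acts on $\hat\pi$ by inner
automorphisms. By (P2), it acts on $\pi$ by inner automorphisms too.
Thus lemma~\ref{lemma:step} applies, and we get $Y_{i+1}\to Y_i$
together with a lift of $f$. By (P1) and (P3),
$$\hat\pi_1(Y_{i+1})=\hat\pi_1(Y_i)\times_{\Out(\hat\pi)}\Aut(\hat\pi)
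=\Pi/\Pi_{i+1},$$
compatibly with the maps from $\pi_1(X)$. This completes the
induction.
\end{proof}

It is natural to ask for a common generalization of
theorems~\ref{thm:main} and \ref{thm:profinite}, in which one assumes
only that $\hat\pi_1(X)$ is a profinite polysurface group. I have not
proved this. Without the $K(\pi,1)$ condition the fibres of $X\to Y_i$
may be finite, and then the above argument does not produce a discrete
surface group normalized by $\pi_1(X)$.

\end{document}
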